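\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathscr B}
\newcommand{\J}{\mathbb J}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathbb M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Lg}{\mathsf L}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Oscillations of Slender Bodies]{Flow-induced Oscillations of Slender Bodies:\\ Hopf Bifurcation without Spectral Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a rigid body that is held by an undamped linear spring and is free to translate in a uniform three-dimensional Navier--Stokes stream. Bonheure, Galdi and Gazzola proved that this system undergoes a Hopf bifurcation provided its linearization has certain spectral properties. We prove that these properties actually occur for \emph{every} sufficiently slender body, in particular for every sufficiently elongated smooth convex body, and for \emph{every} mass ratio. At a suitable small incidence, and for an open set of stiffness matrices, the equilibrium is spectrally stable up to a critical Reynolds number, which we determine asymptotically. There a branch of time-periodic motions bifurcates. For heavy bodies the bifurcation is supercritical. The proof rests on an explicit asymptotic formula for the unsteady force on the body, which exhibits negative damping.

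\smallskip\noindent
{\bf Keywords.} Navier--Stokes equations, fluid-solid interaction, Hopf bifurcation, galloping, slender bodies.

\noindent
{\bf AMS codes.} 76D05, 74F10, 35B32, 35B10.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A steady wind can set a cable, a mast or a bridge deck in periodic motion. One way in which this happens is known as \emph{galloping}. The flow past the clamped structure may be stable, but a small motion of the structure generates a force that feeds that same motion \cite{Bl,DH}. In engineering, galloping is predicted from the sign of the damping part of the force, which is measured or computed. See \cite{ML} for inclined cables, and \cite{Mou,Sab} for the frequency-dependent version of the criterion, based on the hydrodynamic impedance.

The mathematical theory is recent. Galdi \cite{Ga22} and Bonheure, Galdi and Gazzola \cite{BGG} studied a spring-mounted rigid body of arbitrary shape that translates in an unbounded Navier--Stokes stream. The main theorem of \cite{BGG} produces a branch of periodic motions under three hypotheses: the equilibrium is nondegenerate, the linearization has a simple non-resonant imaginary eigenvalue, and this eigenvalue crosses the imaginary axis transversally. The verification is left there to numerical tests. Hypotheses of this type have been checked in other geometries, for instance with computer assistance for a forced planar flow \cite{AK}, and analytically for plane Poiseuille flow \cite{LWZ}. We know of no published verification for a body in an unbounded stream. Thus the question that motivates the theory is left open: \emph{does the stream make an ordinary body oscillate?}

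We answer this question for all slender bodies. Take a body of length $1$ and thickness $\varepsilon\ll1$, such as a prolate spheroid or a rod with rounded ends, and set $\ell=\log(1/\varepsilon)$. Incline it to the stream by an angle of about $\vartheta/\ell$, with $\vartheta$ small and fixed. We prove (Theorem~\ref{main}) that, whatever the mass of the body, there is an open set of stiffness matrices for which the first instability of the equilibrium is a Hopf bifurcation satisfying all the hypotheses of \cite{BGG}. It occurs at a Reynolds number close to $8G_*\ell^2/\vartheta$, where $G_*\in[3,6]$ is an explicit function of the mass. For heavy bodies it is supercritical. No symmetry is assumed, and the admissible thickness does not depend on the shape or on the mass.

The mechanism can be described heuristically as follows. A thin rod that is almost aligned with the stream carries a long sleeve of retarded liquid, which shields it. A cross-flow blows this sleeve aside and increases the axial drag. Hence a small \emph{transverse} velocity causes a large change in the \emph{axial} force. The converse effect is absent, in keeping with the independence principle for yawed cylinders \cite{Sears}. The impedance is therefore asymptotically a triangular matrix with a large off-diagonal entry (Theorem~\ref{force}), and oscillations in a suitable oblique direction extract energy from the stream.

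The inertial correction to the steady force on a slender body was found by Khayat and Cox \cite{KC} through formal matched expansions; see also \cite{JRSK}. The rigorous slender-body theories in \cite{HPS,MOS} concern Stokes flow. Here the Reynolds number tends to infinity with $\ell$, and the wake is not a small perturbation in the linearized equations. We replace the body by a line force, using logarithmic correctors in the spirit of \cite{Al,HPS}. We then control the wake by an energy estimate with a weight that decreases downstream. A further difficulty is that the essential spectrum approaches the imaginary axis, so that our asymptotic formula cannot simply be differentiated there. We obtain simplicity and transversality from Sard's theorem instead.

Some questions remain outside our analysis. Our errors decay only logarithmically in $\varepsilon$, so the slenderness that we require is extreme, and we do not estimate it. The springs are anisotropic. Stability is meant in the spectral sense, and we do not study the stability of the periodic motions.

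The plan is as follows. Sections~\ref{s:form} and \ref{s:func} contain the equations and the function spaces. Section~\ref{s:hopf} recalls the bifurcation theorem of \cite{BGG}. In Section~\ref{s:lin} we construct the equilibrium and compute the force on an oscillating slender body. The main theorem is stated and proved in Section~\ref{s:main}.

\section{Formulation of the Problem}\label{s:form}

The body $\B\subset\R^3$ is the closure of a bounded smooth domain with connected complement $\Omega$. Let the unit vector $d$ be the direction of the stream. In a frame attached to $\B$, the dimensionless equations are
\begin{equation}\label{model}
\begin{gathered}
\partial_tu-\Delta u+\nabla p=\lambda(\dot\chi-d-u)\cdot\nabla u,\qquad \Div u=0\quad\text{in }\Omega,\\
u=\dot\chi-d\ \text{ on }\partial\Omega,\qquad u\to0\ \text{ as }|x|\to\infty,\\
\ddot\chi+\mathbb A\chi+\varpi\int_{\partial\Omega}\mathbb T(u,p)\,\boldsymbol n=0.
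\end{gathered}
\end{equation}
This is system (2.3) of \cite{BGG}, where the axes are chosen so that $d=-e_1$. Here $\lambda>0$ is the Reynolds number, $\chi$ is the displacement, and $\mathbb A$ is the symmetric positive definite stiffness matrix. The number $\varpi>0$ is the mass of a unit volume of liquid divided by the mass of $\B$. Moreover $\mathbb T(u,p)=\nabla u+\nabla u^\top-p\,\mathbb I$, and the unit normal $\boldsymbol n$ points into $\B$.

We write $x=(x_1,x')$ with $x'\in\R^2$, and similarly for other vectors.

\begin{defi}
Let $\varepsilon>0$ be small and $\ell=\log(1/\varepsilon)$. The body $\B$ is \emph{$\varepsilon$-slender} if
\[
\B\subset\{0\le x_1\le1,\ |x'|\le\varepsilon\}
\]
and each cross-section with $1/\ell\le x_1\le1-1/\ell$ contains a segment of length $\varepsilon/\ell^2$.
\end{defi}

\begin{rem}
Let $\B$ be convex, with a diameter $I=[0,1]e_1$, and let $\varepsilon$ be the largest distance of its points from $I$. Then $\B$ contains a triangle with base $I$ and height $\varepsilon$, so it is $\varepsilon$-slender.

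Next, take any smooth body in $\{|x'|\le1\}$ whose projection on the first axis is $[0,1]$. Its image under $x\mapsto(x_1,\varepsilon x')$ is $\varepsilon$-slender for all small $\varepsilon$. To see this, use interior balls at the two ends and a tube joining them.
\end{rem}

We fix $\vartheta\in(0,1)$ and put
\[
d=(\cos\theta,\sin\theta,0),\quad \sin\theta=\vartheta/\ell,\qquad
U=\sqrt\lambda,\quad \Lambda=U/\ell,\quad c=U\sin\theta=\vartheta\Lambda .
\]
In terms of $v=Uu$, $q=Up$, $y=U\chi$ and $\sigma=\dot y$, system \eqref{model} reads
\begin{equation}\label{NS}
\begin{gathered}
\partial_tv+\lambda d\cdot\nabla v-\Delta v+\nabla q=U(\sigma-v)\cdot\nabla v,\quad\Div v=0,\qquad v|_{\partial\Omega}=\sigma-Ud,\\
\ddot y+\mathbb Ay+\varpi F=0,\qquad F:=\int_{\partial\Omega}\mathbb T(v,q)\,\boldsymbol n .
\end{gathered}
\end{equation}
An equilibrium consists of a steady flow $v_0$, with $\sigma=0$, and the displacement that balances its force. Linearizing about it, with time dependence $e^{st}$, gives
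\begin{equation}\label{lin}
\begin{gathered}
sv+\lambda d\cdot\nabla v-\Delta v+\nabla q+U(v_0\cdot\nabla v+v\cdot\nabla v_0)=U\sigma\cdot\nabla v_0,\\
\Div v=0,\qquad v|_{\partial\Omega}=\sigma .
\end{gathered}
\end{equation}
We call $s$ an \emph{eigenvalue} if \eqref{lin}, together with $\sigma=sy$ and $s\sigma+\mathbb Ay+\varpi F=0$, has a nontrivial solution with $v\in W^{2,2}(\Omega)$. This means that $-s$ is an eigenvalue of the operator $\mathscr L_2$ of \cite{BGG}. The equilibrium is \emph{spectrally stable} if no eigenvalue has $\Re s\ge0$, and \emph{unstable} if some eigenvalue has $\Re s>0$.

Whenever \eqref{lin} is uniquely solvable for every $\sigma\in\C^3$, we define the \emph{impedance} $\K(s,\lambda)$ by $F=\K\sigma$. Such an $s$ is an eigenvalue if and only if the matrix
\begin{equation}\label{M}
\M(s,\lambda)=s^2\mathbb I+\mathbb A+\varpi s\,\K(s,\lambda)
\end{equation}
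is singular.

\section{Functional Background}\label{s:func}

Fix $\bar\Lambda>0$. From now on $\B$ is $\varepsilon$-slender, $0<\Lambda\le\bar\Lambda$, and $\ell$ is large in terms of $\vartheta$ and $\bar\Lambda$. Until Subsection~\ref{s:high} we also assume
\[
\Re s\ge0,\qquad |s|\le\ell^{10}.
\]
Constants, including those implied by $\lesssim$, depend only on $\vartheta$ and $\bar\Lambda$. We write
\[
\eta\ \text{ for any bound } C\ell^{-\gamma}\text{ with }\gamma>0,\qquad
\Lg\ \text{ for any bound } C(\log\ell)^C .
\]
Both may change from line to line. In particular $\Lg\eta$ is again of the form $\eta$.

Velocity fields are extended to $\B$ by their constant boundary value. Function spaces are taken over $\R^3$ and are complex, and $\langle\cdot,\cdot\rangle$ is the bilinear $L^2$ pairing. We denote by $\dot H^1\subset L^6$ the homogeneous Sobolev space and by $\|\cdot\|_{-1}$ the norm of its dual $\dot H^{-1}$. Let $\mathcal W$ be the space of solenoidal $H^1$ fields and $\mathcal W_0$ the subspace of those vanishing on $\B$. We normalize the $L^4$ norm by $\|v\|_*=U^{1/2}\|v\|_4$, so that
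\begin{equation}\label{prod}
U\|\Div(v\otimes w)\|_{-1}\le\|v\|_*\|w\|_* .
\end{equation}

Let $\mathbb P$ be the Leray projector, and set
\[
D_s(\xi)=s+\ii\lambda d\cdot\xi+|\xi|^2,\qquad
\widehat{H_sg}=\widehat{\mathbb Pg}/D_s,\qquad
\|v\|_{Y_s}=\|(s+\lambda d\cdot\nabla-\Delta)v\|_{-1}.
\]
Thus $\|H_sg\|_{Y_s}\le\|g\|_{-1}$. Finally, $\Pi$ is the Fourier truncation to $|\xi|\le\ell^8$. The following lemma is a uniform version of the anisotropic $L^4$ embedding used in \cite{BGG}.

\begin{lem}\label{emb}
For $v\in\dot H^1$,
\begin{gather}
\|\nabla v\|_2+U\sup_{x_1}\|v(x_1,\cdot)\|_{L^2(\R^2)}+\|v\|_*\lesssim\|v\|_{Y_s},\label{emb1}\\
\|(1-\Pi)v\|_{Y_s}\lesssim\|\nabla v\|_2,\qquad \|(1-\Pi)v\|_*\lesssim\ell^{-3/2}\|\nabla v\|_2.\label{emb2}
\end{gather}
\end{lem}

\begin{proof}
Since $\Re D_s\ge|\xi|^2$, the gradient bound is clear. Moreover
\[
\int_\R\frac{|\xi|^2}{|D_s|^2}\,d\xi_1\le\Re\int_\R\frac{d\xi_1}{D_s}
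=\Re\frac{2\pi}{\sqrt{\lambda^2\cos^2\theta+4D_s(0,\xi')}}\lesssim U^{-2}.
\]
The Cauchy--Schwarz inequality in $\xi_1$ gives the bound on slices. The $L^4$ bound follows from Ladyzhenskaya's inequality on each slice. For \eqref{emb2}, use $|D_s|\lesssim|\xi|^2$ for $|\xi|\ge\ell^8$, and $\dot H^{3/4}\subset L^4$.
\end{proof}

Let $\delta_I$ be the length measure on $I=[0,1]e_1$. Let $\mathcal A$ be the space of fields $\varphi=\tau+\psi$, where $\tau\in\C^3$ and $\psi=\Pi\psi\in\dot H^1$ is solenoidal. Put $[\varphi]=|\tau|+\|\nabla\psi\|_2$. Then
\begin{equation}\label{trace}
\|\varphi\|_{C^1}\lesssim\ell^{12}[\varphi],\qquad
\|\varphi\|_{L^2(I)}\le\Lg[\varphi],\qquad \|\Pi\delta_I\|_{-1}\le\Lg .
\end{equation}
The first bound is Bernstein's inequality. For the second, estimate the frequencies $|\xi|\le1$ in $L^\infty$, and use $\int_{|\xi'|\le\ell^8}(1+|\xi'|^2)^{-1}d\xi'\lesssim\log\ell$ for the others. This argument also applies to scalar functions, and the third bound follows by duality.

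\section{A Criterion for Time-Periodic Bifurcation}\label{s:hopf}

A steady solution $v_0\in\dot H^1$ is smooth and has the summability properties required in \cite{BGG}; see \cite[Chapter X]{Gab}. In particular $v_0$ and $\nabla v_0$ are bounded, and $H^1$ solutions of \eqref{lin} belong to $W^{2,2}(\Omega)$. We shall use the following result \cite[Section 6.3 and Appendix]{BGG}.

\begin{theo}[Bonheure, Galdi, Gazzola]\label{hopf}
Consider an equilibrium at $\lambda_o>0$, and assume:
\begin{itemize}
\item[(H1)] for $s=0$ and $\sigma=0$, problem \eqref{lin} has no nonzero solution in $\dot H^1\cap L^4$;
\item[(H2)] for some $\omega_o>0$, $\ii\omega_o$ is an algebraically simple eigenvalue, and $\ii k\omega_o$ is not an eigenvalue for any integer $k\ge2$;
\item[(H3)] the continuation $s(\lambda)$ of $\ii\omega_o$ along the local branch of equilibria satisfies $\Re s'(\lambda_o)\ne0$.
\end{itemize}
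Then there is a family of solutions of \eqref{NS}, analytic in a small real parameter $\rho$, with Reynolds number $\lambda(\rho)$ and period $2\pi/\omega(\rho)$. The functions $\lambda(\rho)$ and $\omega(\rho)$ are even, with $\lambda(0)=\lambda_o$ and $\omega(0)=\omega_o$. The solution differs from the equilibrium at $\lambda(\rho)$ by $\rho\,\Re(Xe^{\ii\omega(\rho)t})+O(\rho^2)$, where $X$ is an eigenvector. Up to a phase shift, these are the only nontrivial periodic solutions nearby.
\end{theo}

Here the mean of the velocity perturbation lies in a Banach space embedded in $\dot H^1\cap L^4$, and (H1) is needed only in that space. Its oscillatory part, rescaled to period $2\pi$, lies in $W^{1,2}(L^2(\Omega))\cap L^2(W^{2,2}(\Omega))$.

\section{Analysis of the Linearized Operators}\label{s:lin}

\subsection{The Oseen Problem outside a Slender Body}
Set $\J=\operatorname{diag}(1,2,2)$. We first extend boundary values with almost minimal energy.

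\begin{lem}\label{corr}
There is a real linear operator $Q:\mathcal A\to\mathcal W$ such that $Q\varphi=\varphi$ on $\B$, $Q\varphi$ is supported in $\{|x|\le2\}$, and
\begin{gather}
\|Q\varphi\|_2\lesssim\ell^{-20}[\varphi],\label{Q1}\\
\Big|\langle\nabla Q\varphi,\nabla Q\psi\rangle-\frac{2\pi}{\ell}\int_I\J\varphi\cdot\psi\Big|\le\Lg\ell^{-2}[\varphi][\psi].\label{Q2}
\end{gather}
Moreover, if $\tau\in\C^3$ and $v\in\dot H^1$ is solenoidal and vanishes on $\B$, then
\begin{equation}\label{Q3}
|\langle\nabla Q\tau,\nabla v\rangle|\le\Lg\ell^{-1}|\tau|\,\|\nabla v\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Let $r_o=\exp(-\log^2\ell)$, which is smaller than every power of $1/\ell$. Choose a smooth $Z:\R\to[0,1]$ that equals $1$ on $(-\infty,1-\ell]$, vanishes on $[\log r_o,\infty)$, is affine on $[2-\ell,\log r_o-1]$, and satisfies $|Z'|+|Z''|\lesssim1/\ell$. Its slope on the affine part is $-\gamma$, where $\gamma=\ell^{-1}+O(\Lg\ell^{-2})$.

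By Poincar\'e's homotopy formula, $\varphi=\curl\Psi$ with
\[
\Psi(x)=\int_0^1\Big\{t\varphi_1(x_1,tx')\,(0,-x_3,x_2)+\big(x_3\varphi_2(x_1,tx')-x_2\varphi_3(x_1,tx')\big)e_1\Big\}dt .
\]
Define $Q\varphi=\curl\big(Z(\log\dist(x,I))\,\Psi\big)$. We have
\[
|Q\varphi|\lesssim\|\varphi\|_{C^1},\qquad |\nabla Q\varphi|\lesssim\|\varphi\|_{C^1}/\dist(x,I).
\]
By \eqref{trace} this proves \eqref{Q1}. It also shows that the end caps $x_1\notin[0,1]$ may be ignored in \eqref{Q2} and \eqref{Q3}.

For $0<x_1<1$ let $r=|x'|$, and let $e_r,e_\phi$ be the polar unit vectors. Up to a pointwise error $O(\|\varphi\|_{C^1})$ on $\{r\le r_o\}$, which may also be ignored, $\nabla Q\varphi$ is the $x'$-gradient of
\[
(Z+\tfrac12Z')\varphi_1e_1+Z\varphi'+Z'(\varphi'\cdot e_\phi)e_\phi .
\]
Here $Z=Z(\log r)$ and $\varphi$ is evaluated at $(x_1,0)$. Where $Z$ is affine, the product of two such gradients is
\[
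\gamma^2r^{-2}(\varphi\cdot\psi+\varphi'\cdot\psi')=\gamma^2r^{-2}\,\J\varphi\cdot\psi .
\]
The two transition layers contribute $O(\ell^{-2})\|\varphi\|_{L^2(I)}\|\psi\|_{L^2(I)}$. Integration gives \eqref{Q2}.

For \eqref{Q3}, let $\Sigma=\{1/\ell<x_1<1-1/\ell,\ e^2\varepsilon<r<r_o/e\}$. The same computation gives $\|\nabla Q\tau\|_{L^2(\R^3\setminus\Sigma)}\lesssim|\tau|/\ell$. In $\Sigma$, the field $Q\tau$ solves the Stokes system with pressure $2\gamma\,\tau\cdot e_r/r$. Integrating by parts, we get
\[
\Big|\int_\Sigma\nabla Q\tau:\nabla v\Big|\lesssim\frac{|\tau|}{\ell}\int_{\partial\Sigma}\frac{|v|}{r}.
\]
The flat parts of $\partial\Sigma$ contribute $O(\|\nabla v\|_2)$ to the last integral, by the trace embedding $\dot H^1(\R^3)\to L^4(\R^2)$.

For the cylindrical parts, recall that the means of a function $f$ over concentric planar discs or circles of radii $r_1\le r_2$ differ by at most $C(1+\log(r_2/r_1))^{1/2}\|\nabla f\|_2$. We apply this to $f=|v(x_1,\cdot)|$. We compare the outer circle with the unit disc, on which we use the $L^6$ bound for $v$. For the inner circle we use that $f$ vanishes on a segment of length $\varepsilon/\ell^2$. By the scale-invariant Poincar\'e inequality, its mean over the disc having this segment as a diameter is $O(\|\nabla f\|_2)$. Hence its mean over the concentric disc of radius $10\varepsilon$ is at most $\Lg\|\nabla f\|_2$. By the trace inequality, so is its mean over $\{r=e^2\varepsilon\}$. Integration in $x_1$ completes the proof.
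\end{proof}

Set
\[
a_s(v,\varphi)=\langle sv+\lambda d\cdot\nabla v,\varphi\rangle+\langle\nabla v,\nabla\varphi\rangle .
\]
By \eqref{Q1}, both $a_s(v,Q\varphi)$ and $a_s(Q\varphi,v)$ equal $\langle\nabla v,\nabla Q\varphi\rangle+O(\ell^{-10}\|\nabla v\|_2[\varphi])$. By \eqref{Q2}, $\|\nabla Q\varphi\|_2\le\Lg\ell^{-1/2}[\varphi]$.

\emph{Problem $P_s(g,\sigma)$} is to find a solenoidal $v$ with
\[
v=\sigma\ \text{ on }\B,\qquad a_s(v,\varphi)=\langle g,\varphi\rangle\quad\text{for all }\varphi\in\mathcal W_0 .
\]
We take $g\in H^{-1}$ and $v\in H^1$ if $s\ne0$, and $g\in\dot H^{-1}$ and $v\in\dot H^1$ if $s=0$.

This problem is uniquely solvable. For $s\ne0$, $|a_s(v,\bar v)|$ controls first $\|\nabla v\|_2^2$ and then $\|v\|_2^2$, so the Lax--Milgram lemma applies. For $s=0$ we let $s\downarrow0$ and use the uniqueness theorem for the Oseen problem \cite[Theorem VII.1.2]{Gab}. We denote the solution for $\sigma=0$ by $S_sg$. It satisfies $\|\nabla S_sg\|_2\le\|g\|_{-1}$.

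\begin{prop}\label{oseen}
Let $v$ solve $P_s(g,\sigma)$. Put $u=H_sg$, $N=|\sigma|+\|\nabla u\|_2$ and $h=\|(1-\Pi)g\|_{-1}$.
\begin{itemize}
\item[(a)] $\|v-u\|_{Y_s}\lesssim\eta N+h$ and $\|v-u\|_*\le\eta(N+h)$.
\item[(b)] If $g\in L^{3/2}+L^2$ vanishes on $\B$, the force $F$ of $v$ satisfies
\[
\Big|\frac{\ell}{2\pi}F-\J\Big(\sigma-\int_I\Pi u\Big)\Big|\lesssim\eta N+\ell h .
\]
\item[(c)] If $g=0$, then $\|\nabla v\|_2\lesssim\ell^{-1/2}|\sigma|$ and
\[
\Big\|\Pi v-\frac{2\pi}{\ell}H_s\Pi(\J\sigma\,\delta_I)\Big\|_{Y_s}\le\frac{\eta}{\ell}|\sigma| .
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $\varphi_0=\sigma-\Pi u$ and write $v=\Pi u+Q\varphi_0+w$. Then $w=0$ on $\B$. For $\varphi\in\mathcal W$ define
\[
f(\varphi):=a_s(v-u,\varphi)=a_s(Q\varphi_0+w,\varphi)-\langle(1-\Pi)g,\varphi\rangle .
\]
This functional vanishes on $\mathcal W_0$. The energy inequality therefore gives
\begin{equation}\label{west}
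\|\nabla w\|_2\le\Lg\ell^{-1/2}N+h .
\end{equation}
If $\varphi=\Pi\varphi\in\mathcal W$, then
\[
|f(\varphi)|=|f(Q\varphi)|\le\eta(N+h)\|\nabla\varphi\|_2 .
\]
This says that $\|\Pi(v-u)\|_{Y_s}\le\eta(N+h)$. Together with \eqref{west} and Lemma~\ref{emb}, it proves (a).

In case (b), integration by parts gives $f(Q\tau)=(F+s|\B|\sigma)\cdot\tau$, and $|s||\B|\lesssim\ell^{10}\varepsilon^2$. We evaluate $a_s(Q\varphi_0,Q\tau)$ by \eqref{Q2} and bound $a_s(w,Q\tau)$ by \eqref{Q3} and \eqref{west}. This proves (b).

If $g=0$, then \eqref{Q3} improves \eqref{west} to $\|\nabla w\|_2\le\Lg\ell^{-1}|\sigma|$. Hence, for $\varphi=\Pi\varphi\in\mathcal W$,
\[
f(\varphi)=f(Q\varphi)=\frac{2\pi}{\ell}\int_I\J\sigma\cdot\varphi+O\big(\Lg\ell^{-3/2}|\sigma|\,\|\nabla\varphi\|_2\big).
\]
Since also $\|\nabla Q\sigma\|_2\lesssim\ell^{-1/2}|\sigma|$, this proves (c).
\end{proof}

\subsection{The Flow Generated by a Line Force}
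We shall prescribe the velocity of the body to be $\rho\,\sigma(t)$ and expand the flow in powers $\rho^n$. Two cases are needed:
\begin{itemize}
\item[(I)] $\sigma(t)=m\,e^{st}$, with $s\ne0$, $m\in\C^3$ and $|m|\le\min(1,|s|/\ell^2)$, and $n\le1$;
\item[(II)] $\sigma(t)=2m\cos\omega t$, with $s=\ii\omega$, $\ell^2/2\le\omega\le2\ell^2$ and $m$ a real unit vector, and $n\le3$.
\end{itemize}
Case (II) serves only to find the direction of the bifurcation.

We work with sums $w=\sum_kw_ke^{kst}$, where $k\in\{0,1\}$ in case (I) and $|k|\le3$ in case (II). Norms of such sums are sums of the norms of their harmonics. The operator $H$ acts as $H_{ks}$ on the $k$-th harmonic. We set
\[
\mathcal Sw=UH\big(\sigma(t)\cdot\nabla w\big)
\]
whenever the resulting harmonics are in the admissible range. With $\beta(\xi)=\min(1,|\xi|/\ell)$, define
\[
\mu_k(\xi)=|\xi|\Big(\frac1{|D_{ks}|}+\beta\sum_j\frac1{|D_{js}|}\Big),\qquad
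\|w\|_\Y=\sum_k\|\hat w_k/\mu_k\|_2 .
\]

\begin{lem}\label{shift}
We have $\|w\|_*+\|\nabla w\|_2\lesssim\|w\|_\Y\lesssim\sum_k\|w_k\|_{Y_{ks}}$. Moreover
\begin{equation}\label{symb}
U|m|\,|\xi|\,\mu_k/|D_{k's}|\lesssim\mu_{k'}\qquad\text{for }k'\ne k,
\end{equation}
and consequently $\|\mathcal Sw\|_\Y\lesssim\|w\|_\Y$.
\end{lem}

\begin{proof}
Split the frequency space according to which $|D_{js}|$ is smallest. On the $j$-th piece $\mu_k\lesssim|\xi|/|D_{js}|$, so \eqref{emb1} gives the first inequality. The second is obvious.

If $j\ne k'$, then $|D_{js}|+|D_{k's}|\gtrsim|s|+|\xi|^2$. Hence
\[
\frac{U|m||\xi|}{|D_{js}||D_{k's}|}\lesssim\beta\Big(\frac1{|D_{js}|}+\frac1{|D_{k's}|}\Big).
\]
This handles every term of $\mu_k$ except the one with $j=k'$. For that term use $\beta U|\xi|\lesssim|\xi|^2\le|D_{k's}|$.
\end{proof}

Our approximations to the Taylor coefficients of the flow are
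\[
V_0=-2\pi\Lambda\,H_0\Pi(\J d\,\delta_I),\qquad V_n=\mathcal SV_{n-1}.
\]
They need not be small. However, they are almost parallel to $e_1$ and vary slowly in that direction, so they hardly interact.

\begin{lem}\label{line}
We have $\|V_n\|_\Y\le\Lg$, $\|V_n\|_*\lesssim\Lambda$ and
\begin{equation}\label{null}
U\|\Div(V_i\otimes V_j)\|_{-1}\le\eta .
\end{equation}
If $U\ge\sqrt\ell$, there is a scalar function $W_0$ with $\|V_0-W_0e_1\|_*\le\eta$ whose Fourier transform is supported in $|\xi_1|\le\ell^{1/20}$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{trace} and Lemma~\ref{shift}.

For a function $w$ put $\tilde w(x_1,x')=w(x_1,x'/U)$. Then $\|w\|_*=\|\tilde w\|_4$ and $U\|w\|_2=\|\tilde w\|_2$. The Fourier variables of $\tilde w$ are $\xi_1$ and $\zeta=(\zeta_2,\zeta_3)=\xi'/U$. With $\nu=s/\lambda$, set
\[
\tilde D_j:=D_{js}/\lambda=j\nu+\ii\xi_1\cos\theta+\ii c\zeta_2+|\zeta|^2+\xi_1^2/U^2 .
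\]
By \eqref{symb} and induction, the Fourier transform of every harmonic of $\tilde V_n$ is bounded by a constant times
\[
\Theta=\Lambda(1+|\xi_1|)^{-1}\sum_j|\tilde D_j|^{-1}.
\]
Use $|\tilde D_j|\ge|\zeta|^2$ for $|\zeta|\ge1$, and $|\tilde D_j|\ge|\zeta|\,|\Im\tilde D_j|^{1/2}$ for $|\zeta|\le1$. Integrating first in $\xi_1$, we find
\begin{equation}\label{HY}
\int\Theta^{4/3}\big(|\xi_1|^{1/4}+|\zeta|^{1/4}+|\zeta|^{-1/4}\big)\,d\xi_1d\zeta\lesssim\Lambda^{4/3}.
\end{equation}
The Hausdorff--Young inequality gives $\|V_n\|_*\lesssim\Lambda$. If $U\le\sqrt\ell$, then $\Lambda\le\ell^{-1/2}$ and \eqref{null} follows from \eqref{prod}.

Let $U\ge\sqrt\ell$ and $K=\ell^{1/20}$. Let $W_n$ be the first component of $V_n$, truncated to the frequencies
\[
|\xi_1|\le K,\qquad K^{-1}\le|\zeta|\le K .
\]
Each harmonic of $\hat V_n$ is a scalar multiple of $\mathbb P(\xi)\J d$, and on this set $\mathbb P(\xi)\J d=e_1+O(\theta+K^2/U)$. Hence \eqref{HY} gives $\|V_n-W_ne_1\|_*\le\eta$.

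It remains to bound $U\|\partial_1(W_iW_j)\|_{-1}$. Since $\|\tilde W_n\|_2\lesssim K$, the Fourier transform of $\tilde W_i\tilde W_j$ is $O(K^2)$. It is supported in $|\xi_1|,|\zeta|\le2K$. Using $\xi_1^2/|\xi|^2\le|\xi_1|/(U|\zeta|)$, we obtain
\[
U^2\|\partial_1(W_iW_j)\|_{-1}^2\lesssim K^7/U\le\ell^{-3/20}.\qedhere
\]
\end{proof}

\subsection{The Equilibrium and Its Wake}
For $w\in L^4$ define an operator on $L^4$ by
\[
T_s^wv=US_s\Div(w\otimes v+v\otimes w).
\]
The next lemma is the step that allows $\Lambda$ to be large.

\begin{lem}\label{inv}
If $\|w-V_0\|_*\le\eta$, then $1+T_s^w$ is invertible on $L^4$, and its inverse has norm $O(1)$.
\end{lem}

\begin{proof}
By \eqref{prod} and Proposition~\ref{oseen}(a), $\|T_s^w\|\lesssim\|w\|_*$. This settles the case $U\le\sqrt\ell$. Otherwise let $W=W_0e_1$. By the same proposition, $T_s^w$ differs in norm by at most $\eta$ from the whole-space operator
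\[
T^0v=UH_s\Div(W\otimes v+v\otimes W).
\]
By the method of continuity it suffices to prove $\|v\|_*\lesssim\|f\|_*$ whenever $v+tT^0v=f$ with $t\in[0,1]$.

The field $u=v-f$ solves
\[
(s+\lambda d\cdot\nabla-\Delta)u+\nabla q=\Div\mathbb E,\qquad \mathbb E=-tU(W\otimes v+v\otimes W),
\]
in $\R^3$, and $\|u\|_{Y_s}+\|q\|_2\lesssim\|\mathbb E\|_2\lesssim\|v\|_*$. Put
\[
b(x_1)=U^2\int_{\R^2}|W|^4dx',\qquad \phi(x_1)=\exp\Big(-C_1\int_{-\infty}^{x_1}b\Big),
\]
with $C_1$ a large absolute constant. Then $\int b=\|W\|_*^4\lesssim1$, so $1\lesssim\phi\le1$. Bernstein's inequality in $x_1$ gives $\sup b\lesssim\ell^{1/20}$. Therefore $\|\phi'\|_{L^2(\R)}/U\le\eta$.

Test the equation with $\phi\bar u$ and take real parts. This is justified by approximating $\mathbb E$ in $L^2$ by fields with Fourier transform in $C_0^\infty(\R^3\setminus\{0\})$. We get
\[
\frac{C_1U^2\cos\theta}{2}\int\phi\,b|u|^2+\int\phi|\nabla u|^2
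\le\int\phi|\mathbb E||\nabla u|+\int|\phi'||u|\big(|\nabla u|+|q|+|\mathbb E|\big).
\]
By the bound on slices in \eqref{emb1}, the last integral is at most $\eta\|v\|_*^2$. Next, $|\mathbb E|\le2U|W|(|u|+|f|)$. Ladyzhenskaya's inequality on slices and Young's inequality give
\[
\int\phi|\mathbb E||\nabla u|\le\frac12\int\phi|\nabla u|^2+C_2U^2\int\phi\,b|u|^2+C\|f\|_*^2,
\]
with $C_2$ absolute. Choosing $C_1$ large, we conclude that
\[
\|\nabla u\|_2^2+U^2\int b|u|^2\lesssim\|f\|_*^2+\eta\|v\|_*^2 .
\]
By Ladyzhenskaya's inequality again, the left side controls $U^2\|W\otimes u\|_2^2$. Thus
\[
\|v\|_*\lesssim\|f\|_*+\|\mathbb E\|_2\lesssim\|f\|_*+\eta\|v\|_* .\qedhere
\]
\end{proof}

\begin{prop}\label{equil}
For $0<\lambda\le\bar\Lambda^2\ell^2$ there is a steady flow $v_0$, analytic in $\lambda$ with values in $\dot H^1\cap L^4$, such that
\begin{equation}\label{v0}
\|\nabla v_0\|_2\lesssim\sqrt\ell,\qquad\|v_0-V_0\|_*\le\eta,\qquad\|\mathcal Sv_0-V_1\|_\Y\le\eta .
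\end{equation}
It satisfies {\rm(H1)}. For $s\ne0$ the impedance $\K(s,\lambda)$ is well defined, and it extends analytically to a neighborhood of $(s,\lambda)$.
\end{prop}

\begin{proof}
Let $w$ solve $P_0(0,-Ud)$. By Proposition~\ref{oseen}(c), $\|\nabla w\|_2\lesssim\sqrt\ell$ and $\|\Pi w-V_0\|_{Y_0}\le\eta$. By Lemma~\ref{emb}, $\|w-V_0\|_*\le\eta$. The field $v_0=w+r$ is a steady flow if
\[
(1+T_0^w)r=-US_0\Div(w\otimes w)-US_0\Div(r\otimes r).
\]
The first term on the right has $Y_0$ norm at most $\eta$, by \eqref{null}. Lemma~\ref{inv} and the contraction principle give a real solution with $\|r\|_*\le\eta$, unique in a ball of fixed radius. The equation then gives $\|r\|_{Y_0}\le\eta$. Since also
\[
\|\mathcal S(1-\Pi)w\|_\Y\lesssim U\|(1-\Pi)w\|_2\le\eta,
\]
we obtain \eqref{v0}.

The maps $S_0:\dot H^{-1}\to Y_0$ and $d\cdot\nabla:Y_0\to\dot H^{-1}$ are bounded. By a Neumann series, $S_0$ and $w$ are therefore analytic in $\lambda$. By the implicit function theorem, so is $v_0$.

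A solution in $L^4$ of \eqref{lin} with $\sigma=0$ satisfies $(1+T_s^{v_0})v=0$, so it vanishes. For $s=0$ this is (H1). For $s\ne0$, the operator $\mathcal W_0\to\mathcal W_0'$ defined by the left side of \eqref{lin} has the inverse $(1+T_s^{v_0})^{-1}S_s$. This operator is analytic in $(s,\lambda)$, and invertibility is an open property. The assertion on $\K$ follows.
\end{proof}

\subsection{The Force on an Oscillating Body}
Insert the body velocity $\rho\sigma(t)$ and the formal series $\sum\rho^nv_n$ in the fluid equations of \eqref{NS}. For $n\ge1$ this gives the linear problems
\begin{equation}\label{hier}
\begin{gathered}
(\partial_t+\lambda d\cdot\nabla-\Delta)v_n+\nabla q_n=g_n:=U\sigma\cdot\nabla v_{n-1}-U\sum_{i=0}^n\Div(v_i\otimes v_{n-i}),\\
\Div v_n=0,\qquad v_n=\delta_{n1}\sigma\ \text{ on }\B .
\end{gathered}
\end{equation}
By Lemma~\ref{inv} they are uniquely solvable, one harmonic at a time. (The zeroth harmonic of $\sigma\cdot\nabla v_1$ is in $\dot H^{-1}$ because $v_1\in L^2$.) Let $F_n$ be the force of $v_n$, and $F_{n,k}$ its $k$-th harmonic. For $G\in\C$ put
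\[
\J_G=\begin{pmatrix}1&G&0\\0&2&0\\0&0&2\end{pmatrix}.
\]

\begin{theo}\label{force}
The following formulas hold as $\varepsilon\to0$, uniformly over all $\varepsilon$-slender bodies and all $0<\lambda\le\bar\Lambda^2\ell^2$.

{\rm(a)} Uniformly for $\Re s\ge0$ and $0<|s|\le\ell^{10}$, with $\nu=s/\lambda$,
\[
\frac{\ell}{2\pi}\K(s,\lambda)=\J_\Gamma+o(1)\Big(1+\frac{\ell^2}{|s|}\Big),\qquad
\Gamma=\frac{\Lambda c}{4}\int_0^1(1-\alpha)\,e^{-c^2\alpha/4}\,\frac{1-e^{-\nu\alpha}}{\nu\alpha}\,d\alpha .
\]

{\rm(b)} Uniformly in case {\rm(II)}, with $\psi=\omega\alpha/(2\lambda)$,
\[
\frac{\ell}{2\pi}F_{3,1}=-\frac{3\Lambda c\,m_2}{16}\,e_1\int_0^1\alpha(1-\alpha)\,e^{-c^2\alpha/4}
\Big(|m'|^2-\frac{\alpha c^2m_2^2}{6}\Big)\frac{\sin^3\psi}{\psi^3}\,e^{-\ii\psi}\,d\alpha+o(1).
\]
\end{theo}

\begin{proof}
\emph{Step 1: reduction to the line force.} We show by induction that
\begin{equation}\label{ind}
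\|v_n-V_n\|_\Y\le\eta\qquad(n\ge1).
\end{equation}
Let $g_n^\flat$ be $g_n$ without the terms $i=0$ and $i=n$. By \eqref{v0}, the induction hypothesis and Lemmas~\ref{shift} and \ref{line}, we have $\|Hg_n^\flat-V_n\|_\Y\le\eta$.

All the $v_i$ with $i<n$ satisfy $\|\nabla v_i\|_2\lesssim\sqrt\ell$. Hence $\|v_i\cdot\nabla v_j\|_{3/2}\lesssim\ell$. Since $L^{3/2}\subset\dot H^{-1/2}$, we get
\begin{equation}\label{hf}
\|(1-\Pi)g_n^\flat\|_{-1}\lesssim\ell^{-2}.
\end{equation}
Let $v_n^\flat$ solve \eqref{hier} with $g_n^\flat$ in place of $g_n$. Proposition~\ref{oseen}(a) gives $\|v_n^\flat-V_n\|_\Y\le\eta$.

Let $T$ act as $T_{ks}^{v_0}$ on the $k$-th harmonic. Then $v_n+Tv_n=v_n^\flat$, that is,
\[
(1+T)(v_n-V_n)=(v_n^\flat-V_n)-TV_n .
\]
By \eqref{null} and \eqref{v0}, the right side has $\Y$ norm at most $\eta$. Lemma~\ref{inv} gives $\|v_n-V_n\|_*\le\eta$. Since $\|Tw\|_\Y\lesssim\|w\|_*$, \eqref{ind} follows.

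Now \eqref{hf} holds for $g_n$ as well, and $\|Hg_n-V_n\|_\Y\le\eta$. Proposition~\ref{oseen}(b) and \eqref{trace} yield
\begin{equation}\label{Fn}
\frac{\ell}{2\pi}F_n=\J\Big(\delta_{n1}\sigma-\int_IV_n\Big)+O(\eta).
\end{equation}

\emph{Step 2: the parabolic limit.} Let $n\in\{1,3\}$. In the variables of Lemma~\ref{line}, each harmonic of $\int_IV_n$ is a finite sum of integrals
\begin{equation}\label{int}
-\frac{\Lambda}{(2\pi)^2}\int_{|\xi|\le\ell^8}|\hat{\mathbf 1}_{[0,1]}(\xi_1)|^2\,
\frac{\mathbb P(\xi)\J d}{\tilde D_0}\prod_{j=1}^n\frac{\ii\,m\cdot\xi/U}{\tilde D_{k_j}}\;d\xi_1d\zeta,
\end{equation}
where $k_0=0$ and $|k_j-k_{j-1}|=1$. We have
\[
|\tilde D_k\tilde D_{k\pm1}|\gtrsim|\xi/U|^2\big(|\nu|+|\xi/U|^2\big),
\]
and $|\nu|\gtrsim1$ in case (II). Hence the integrand is bounded by
\[
C|m|\,(1+|\xi_1|)^{-2}\,|\zeta|^{-1}(|\nu|+|\zeta|^2)^{-1}.
\]

Define the parabolic version of \eqref{int} by dropping the truncation and making the replacements
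\[
\mathbb P(\xi)\J d\to e_1,\qquad \xi/U\to(0,\zeta),\qquad \tilde D_k\to k\nu+\ii\xi_1+\ii c\zeta_2+|\zeta|^2 .
\]
Its integrand obeys the same bound. With $z=s/\ell^2$, both versions are thus
\[
O\big(\Lambda|m||\nu|^{-1/2}\big)=O\big(\Lambda^2\min(|z|^{1/2},|z|^{-1/2})\big).
\]
So both are small unless $\Lambda$ and $|z|$ stay in compact subsets of $(0,\infty)$. In the latter case $U\to\infty$, and dominated convergence applies along every sequence on which $(\Lambda,z,m)$ converges. The difference of the two versions therefore tends to zero uniformly.

\emph{Step 3: evaluation.} The parabolic integrals add up to $e_1$ times the integral over $I$ of the coefficient of $\rho^n$ in the solution of
\[
\big(\lambda^{-1}\partial_t+\partial_1+(ce_2-\rho\sigma')\cdot\nabla_{x'}-\Delta_{x'}\big)W=-2\pi\Lambda\,\delta_I .
\]
Let $\sigma_\alpha(t)$ be the mean of $\sigma'$ over $(t-\alpha/\lambda,t)$. By Duhamel's formula, the Fourier transform of $W$ in $x'$ is
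\[
-2\pi\Lambda\int_0^\infty\mathbf 1_{[0,1]}(x_1-\alpha)\exp\big(-\alpha|\zeta|^2-\ii\alpha\zeta\cdot(ce_2-\rho\sigma_\alpha)\big)\,d\alpha .
\]
For $n\ge1$, the coefficient of $\rho^n$ in this expression is absolutely integrable over $\zeta\in\R^2$ and $x_1\in(0,1)$. Performing the Gaussian integral, we find that $-\int_IV_n$ equals, up to $o(1)$,
\begin{equation}\label{law}
\frac\Lambda2\,e_1\int_0^1\frac{1-\alpha}{\alpha}\,\frac1{n!}\,\partial_\rho^n
\exp\Big(-\frac\alpha4(ce_2-\rho\sigma_\alpha)\cdot(ce_2-\rho\sigma_\alpha)\Big)\Big|_{\rho=0}\,d\alpha .
\end{equation}

In case (I), $\sigma_\alpha=m'e^{st}(1-e^{-\nu\alpha})/(\nu\alpha)$. Then \eqref{Fn} and \eqref{law} give (a), after division by $|m|=\min(1,|s|/\ell^2)$.

In case (II), $\sigma_\alpha=Bm'$ with $B=2\psi^{-1}\sin\psi\,\cos(\omega t-\psi)$. The coefficient of $\rho^3$ in the exponential is
\[
-\tfrac18\,e^{-c^2\alpha/4}\,\alpha^2c\,m_2\big(|m'|^2-\tfrac16\alpha c^2m_2^2\big)B^3 .
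\]
The first harmonic of $B^3$ is $3\psi^{-3}\sin^3\psi\;e^{-\ii\psi}$. This gives (b).
\end{proof}

\subsection{High Frequencies}\label{s:high}

\begin{lem}\label{high}
If $\Re s\ge0$ and $|s|\ge\ell^{10}$, then $s$ is not an eigenvalue, whatever $\mathbb A$ and $\varpi$ are.
\end{lem}

\begin{proof}
Let $\|v\|_s^2=\|\nabla v\|_2^2+|s|\|v\|_2^2$. The form of $s-\Delta$ is coercive in modulus for this norm. By \eqref{v0}, the other terms on the left of \eqref{lin}, tested with $\varphi$, are bounded by
\[
C\|\nabla v\|_2\big(\ell^2\|\varphi\|_2+\ell^{3/2}\|\varphi\|_3\big)\lesssim\ell^{-1}\|v\|_s\|\varphi\|_s .
\]
So \eqref{lin} is uniquely solvable, and $\|v\|_s\lesssim\|Q\sigma\|_s+|\sigma|$. By Lemma~\ref{corr} this implies $\|v\|_2\lesssim\ell^{-5}|\sigma|$. On the other hand, \eqref{Q2} and \eqref{Q3}, applied to $v-Q\sigma$, give $|\sigma|\lesssim\sqrt\ell\,\|\nabla v\|_2$.

Test \eqref{lin} with $\bar v$ in $\Omega$. The transport field $\lambda d+Uv_0$ vanishes on $\partial\Omega$. Hence, for $\sigma\ne0$,
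\[
\Re(\bar\sigma\cdot\K\sigma)\ge\|\nabla v\|_2^2-C\ell^{3/2}\big(\|v\|_2^{1/2}\|\nabla v\|_2^{3/2}+|\sigma|\|v\|_2\big)
\ge\tfrac12\|\nabla v\|_2^2>0 .
\]
It follows that $\Re(s^{-1}\bar\sigma\cdot\M\sigma)>0$, so $\M$ is invertible.
\end{proof}

\section{The Bifurcation Result}\label{s:main}

\subsection{Reduction to a Matrix Problem}
Set
\begin{equation}\label{scal}
\kappa=\frac{2\pi\varpi}{\ell^3+2\pi\varpi}\in(0,1),\qquad
\mathbb A=(\ell^4+2\pi\varpi\ell)\,\mathbb B,\qquad
\mathbb B_0=\begin{pmatrix}2&1&0\\1&2&0\\0&0&2\end{pmatrix}.
\end{equation}
With $s=\ell^2z$ and $\mathbb L(z)=\frac{\ell}{2\pi}\K(\ell^2z,\lambda)$, the determinant of \eqref{M} is a positive multiple of
\begin{equation}\label{f}
f(z)=\det\big((1-\kappa)z^2\mathbb I+\mathbb B+\kappa z\,\mathbb L(z)\big).
\end{equation}

For $\Re z\ge0$, $|z|\ge1$, $\kappa\in[0,1]$ and $|\Gamma|\le12$, the triangular matrix $(1-\kappa)z\mathbb I+\kappa\J_\Gamma$ has a uniformly bounded inverse. Hence there are absolute constants $R\ge2$ and $\delta_0>0$ such that
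\begin{equation}\label{R}
f(z)\ne0\quad\text{if }\ \Re z\ge0,\ \ |z|\ge R,\ \ |\mathbb B-\mathbb B_0|\le1,\ \ |\mathbb L(z)-\J_\Gamma|\le\delta_0,\ \ |\Gamma|\le12 .
\end{equation}
Let $\mathcal D=\{\Re z\ge0,\ 0<|z|\le R\}$. For $\kappa\in[0,1]$ define $\omega_*=\omega_*(\kappa)>0$ and $G_*=G_*(\kappa)$ by
\begin{equation}\label{star}
\frac{G_*}{3}=2-(1-\kappa)\omega_*^2=\sqrt{1+2\kappa^2\omega_*^2}.
\end{equation}
Both are continuous, with $\omega_*\ge1$ and $3\le G_*\le6$. Moreover $\omega_*(0)=1$, $G_*(0)=3$ and $G_*(1)=6$.

\begin{lem}\label{matrix}
For each $\delta\in(0,1/4)$ there is $\delta_1>0$ with the following property. Let $\kappa\in(0,1)$ and $G\in[0,12]$, and let $\mathbb B$ be real symmetric with $|\mathbb B-\mathbb B_0|\le\delta_1$. Let $\mathbb L$ be any matrix function, holomorphic near $\mathcal D$, with $|z|\,|\mathbb L(z)-\J_G|\le\delta_1$ on $\mathcal D$. Then the function \eqref{f} satisfies:
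\begin{itemize}
\item[(i)] if $G\le(1-\delta)G_*$, it has no zero in $\mathcal D$;
\item[(ii)] if $G\ge(1+\delta)G_*$, it has a zero with $\Re z>0$;
\item[(iii)] at every zero $z\in\mathcal D\cap\ii\R$ we have $\big||z|-\omega_*\big|<\delta$ and $|G/G_*-1|<\delta$, and the derivative of $f(z)$ with respect to $\mathbb B$ has real rank two.
\end{itemize}
\end{lem}

\begin{proof}
For $\mathbb B=\mathbb B_0$ and $\mathbb L=\J_G$ we have $f=PP_3$, where
\[
P_3=(1-\kappa)z^2+2\kappa z+2,\qquad P=\big((1-\kappa)z^2+\kappa z+2\big)P_3-1-\kappa Gz .
\]
With $X=2-(1-\kappa)\omega^2$,
\[
P(\ii\omega)=E+\ii\kappa O,\qquad E=X^2-1-2\kappa^2\omega^2,\qquad O=\omega(3X-G).
\]
Let $\kappa>0$. The zeros of $P_3$ have negative real part. The polynomial $P$ has imaginary zeros only for $G=G_*$, and they are $\pm\ii\omega_*$.

For $\kappa<1$, the Routh--Hurwitz criterion says that all zeros of $P$ have negative real part exactly when $G<6$ and $E<0$ at the positive zero of $O$. The second condition is
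\[
\frac{G^2}9-1-\frac{2\kappa^2(6-G)}{3(1-\kappa)}<0,
\]
which is equivalent to $G<G_*$. For $\kappa=1$ we have $P=2z^2+(6-G)z+3$, with the same conclusion. By continuity, $P$ has a zero with $\Re z>0$ if and only if $G>G_*$.

Suppose now that the assertions on the zeros fail along a sequence with $\delta_1\to0$. We may assume that $\kappa$ and $G$ converge.

If $\lim\kappa>0$, then $f$ converges to $PP_3$ uniformly on $\mathcal D$. The facts above and Hurwitz's theorem give a contradiction.

If $\kappa\to0$, let $\omega_j^2$ be the eigenvalues of $\mathbb B/(1-\kappa)$. They tend to $1,2,3$, and the corresponding eigenvectors of $\mathbb B_0$ are
\[
m^{(1)}=(e_1-e_2)/\sqrt2,\qquad m^{(2)}=e_3,\qquad m^{(3)}=(e_1+e_2)/\sqrt2 .
\]
Since $\kappa z\mathbb L=O(\kappa)$, every zero in $\mathcal D$ has the form $\pm\ii\omega_j+\kappa w$ with $w$ bounded and $\Re w\ge0$. Expand the determinant in an eigenbasis of $\mathbb B$. Locally uniformly in $\Re w\ge0$, the function $\kappa^{-1}f(\pm\ii\omega_j+\kappa w)$ converges to a nonzero multiple of
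\[
2w+m^{(j)}\cdot\J_Gm^{(j)} .
\]
The three constants $m^{(j)}\cdot\J_Gm^{(j)}$ are $(3-G)/2$, $2$ and $(3+G)/2$. Since $G_*(0)=3$ and $\omega_*(0)=1$, we again have a contradiction.

It remains to check the rank. For $z=\ii\omega$, the pair $(\Re f,\kappa^{-1}\Im f)$ is a polynomial in $\omega$, $\kappa$, $\mathbb B$ and the real and imaginary parts of $\mathbb L(z)$. By what we have proved and by compactness, it is enough to check that its derivative in $\mathbb B$ has rank two at
\[
\omega=\pm\omega_*,\qquad\mathbb B=\mathbb B_0,\qquad\mathbb L=\J_{G_*},\qquad\kappa\in[0,1].
\]
Vary only $\mathbb B_{11}$ and $\mathbb B_{22}$. The factor $P_3$ does not change. The pair is then the image of $(E,O)$ under a fixed linear map with determinant $X^2+4\kappa^2\omega^2>0$. Finally,
\[
\det\frac{\partial(E,O)}{\partial(\mathbb B_{11},\mathbb B_{22})}=\det\begin{pmatrix}X&X\\2\omega&\omega\end{pmatrix}=-\frac{G_*\omega}{3}\ne0 .\qedhere
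\]
\end{proof}

\subsection{Existence of Flow-induced Oscillations}
We can now state the main result.

\begin{theo}\label{main}
For every $\delta\in(0,1/4)$ there are $\delta_1,\vartheta_0>0$, and for every $\vartheta\in(0,\vartheta_0]$ there is $\varepsilon_0>0$, such that the following holds. Let $\B$ be any $\varepsilon$-slender body with $\varepsilon<\varepsilon_0$, at the incidence $\sin\theta=\vartheta/\ell$. Let $\varpi>0$ be arbitrary. With the notation \eqref{scal} and \eqref{star}, put
\[
\lambda_*=8G_*(\kappa)\,\ell^2/\vartheta .
\]
Then \eqref{model} has an analytic branch of equilibria for $0<\lambda\le2\lambda_*$. For all $\mathbb B$ in an open subset of full measure of the ball $|\mathbb B-\mathbb B_0|<\delta_1$ of real symmetric matrices, there is $\lambda_o$ with $|\lambda_o/\lambda_*-1|<\delta$ and the following properties.

\smallskip\noindent
{\rm(a) Loss of stability.} The equilibrium is spectrally stable for all $\lambda\in(0,\lambda_o)$. It is unstable for $\lambda$ slightly above $\lambda_o$, and for all $\lambda\in[(1+\delta)\lambda_*,2\lambda_*]$.

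\smallskip\noindent
{\rm(b) Hopf bifurcation.} Hypotheses {\rm(H1)--(H3)} hold at $\lambda_o$, with $|\omega_o/\ell^2-\omega_*(\kappa)|<\delta$. Hence an analytic, locally unique family of time-periodic solutions bifurcates from the equilibrium, as described in Theorem~\ref{hopf}. The displacement of the body is non-constant for every small $\rho\ne0$.

\smallskip\noindent
{\rm(c) Supercriticality.} There is $\varpi_0=\varpi_0(\B,\vartheta)>0$ such that, if $\varpi<\varpi_0$, then $\lambda(\rho)=\lambda_o+\lambda_2\rho^2+O(\rho^4)$ with $\lambda_2>0$.
\end{theo}

\begin{proof}
\emph{Choice of the constants.} Take $\delta_1\le1/100$ from Lemma~\ref{matrix}. Let $\bar\Lambda^2=96/\vartheta$ and
\[
G=\frac{\Lambda c}{8}=\frac{\vartheta\lambda}{8\ell^2}\in(0,12].
\]
Then $G/G_*=\lambda/\lambda_*$, and Proposition~\ref{equil} provides the equilibria. The coefficient $\Gamma$ of Theorem~\ref{force} satisfies $|\Gamma|\le G$ and
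\[
|\Gamma-G|\le G\,(c^2+|\nu|)=8\vartheta G^2+\vartheta|z|/8 .
\]
Choose $\vartheta_0\le1/96$ so that $R\,|\Gamma-G|\le\delta_1/2$ for $|z|\le R$. By Theorem~\ref{force}(a), for small $\varepsilon$ Lemma~\ref{matrix} applies on $\mathcal D$, and \eqref{R} applies for $R\le|z|\le\ell^8$. None of these choices involves $\varpi$ or the shape of $\B$.

By (H1) and Lemma~\ref{high}, the eigenvalues with $\Re s\ge0$ are exactly the points $\ell^2z$ with $z\in\mathcal D$ and $f(z)=0$. These zeros stay away from $z=0$, where the matrix in \eqref{f} is close to $\mathbb B_0$.

\emph{Choice of the stiffness.} Consider the analytic map
\[
(\omega,\lambda,\mathbb B)\mapsto\det\M(\ii\omega,\lambda)\in\C,\qquad\omega>0,\quad0<\lambda<2\lambda_* .
\]
By Lemma~\ref{matrix}(iii), it is a submersion at each of its zeros. By the parametric form of Sard's theorem, for almost every $\mathbb B$ the value $0$ is regular for the map $(\omega,\lambda)\mapsto\det\M(\ii\omega,\lambda)$. The set of such $\mathbb B$ is open, because the zeros $(\omega,\lambda)$ stay in a compact set. Fix $\mathbb B$ in this set.

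Regularity means that $\ii\,\partial_s\det\M$ and $\partial_\lambda\det\M$ are linearly independent over $\R$. Thus every imaginary zero of $\det\M$ is simple, and its continuation satisfies $\Re s'(\lambda)\ne0$.

\emph{Proof of {\rm(a)} and {\rm(b)}.} By Lemma~\ref{matrix} and compactness, there is a smallest $\lambda_o$ at which some eigenvalue has $\Re s\ge0$. A zero with $\Re s>0$ would persist for slightly smaller $\lambda$. So this eigenvalue is imaginary, and by conjugation we may write it as $\ii\omega_o$ with $\omega_o>0$. Lemma~\ref{matrix}(iii) gives the bounds on $\lambda_o$ and $\omega_o$. The minimality of $\lambda_o$ gives $\Re s'(\lambda_o)>0$. Together with Lemma~\ref{matrix}(ii), this proves (a) and (H3).

For $k\ge2$ we have $k\omega_o/\ell^2>2(\omega_*-\delta)>\omega_*+\delta$. Hence $\ii k\omega_o$ is not an eigenvalue.

To prove algebraic simplicity, let $X(s,y)=(v,sy,y)$, where $v$ solves \eqref{lin} with $\sigma=sy$. The eigenvectors at $s=\ii\omega_o$ are the $X(s,y_\circ)$ with $\M y_\circ=0$, and they span a line. Suppose that there is a generalized eigenvector $X_1$. After normalization, $X_1$ solves the eigenvalue equations differentiated in $s$. Then $X_1-\partial_sX(s,y_\circ)$ solves \eqref{lin} with $\sigma=sy$, so it equals $X(s,y_1)$ for some $y_1$. The equation of the body now gives $\M y_1+\partial_s\M\,y_\circ=0$. This is impossible at a simple zero of $\det\M$.

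Thus (H2) holds, and (H1) is part of Proposition~\ref{equil}. Theorem~\ref{hopf} applies. Since $y_\circ\ne0$, the body moves.

\emph{Proof of {\rm(c)}.} Here $\B$ and $\vartheta$ are fixed. The symbols $O$ and $o$ refer to $\varpi\to0$, uniformly in $\mathbb B$. Let $m$ be a unit eigenvector for the lowest eigenvalue of $\mathbb B$; then $m_1m_2<-1/4$. Locally uniformly in $(s,\lambda)$, and with derivatives,
\[
\M=s^2\mathbb I+\ell^4\mathbb B+O(\varpi).
\]
So $\omega_o^2/\ell^4$ is within $o(1)$ of that eigenvalue, and $\M(2\ii\omega_o,\lambda_o)$ has a bounded inverse. We normalize the right and left null vectors of $\M(\ii\omega_o,\lambda_o)$ by
\[
\ii\omega_oy_\circ=m+o(1),\qquad y^\dagger=m+o(1).
\]

Expand the family of Theorem~\ref{hopf} in $\rho$ and in harmonics, with first-order displacement $2\Re(y_\circ e^{\ii\omega t})$ and $\omega(\rho)=\omega_o+\omega_2\rho^2+O(\rho^4)$. At order $\rho^2$, the second harmonic $y_{2,2}$ of the displacement satisfies $\M(2\ii\omega_o,\lambda_o)y_{2,2}=O(\varpi)$, so it is $O(\varpi)$. The mean displacement does not enter the fluid equations. Hence the harmonics $0$ and $\pm2$ of the second-order velocity are, up to $o(1)$, those of $v_2$ in case (II).

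Only these harmonics contribute to the first harmonic at order $\rho^3$. The equation of the body therefore gives
\[
\M y_{3,1}+(\ii\omega_2\,\partial_s\M+\lambda_2\,\partial_\lambda\M)\,y_\circ+\varpi\big(F_{3,1}+o(1)\big)=0 .
\]
We have $y^\dagger\cdot\partial_\lambda\M\,y_\circ=-s'(\lambda_o)\,y^\dagger\cdot\partial_s\M\,y_\circ$ and $y^\dagger\cdot\partial_s\M\,y_\circ=2+o(1)$. Multiply the equation by $y^\dagger$, divide by the latter quantity, and take real parts:
\[
\lambda_2\,\Re s'(\lambda_o)=\frac\varpi2\big(\Re(m\cdot F_{3,1})+o(1)\big).
\]
At $\lambda_o$ we have $2\le G\le12$. Hence $\Lambda c=8G\ge16$, $c^2=8\vartheta G\le1$ and $\omega_o/\lambda_o\le1$. The integral in Theorem~\ref{force}(b) therefore has real part bounded below by a positive absolute constant. Since $m_1m_2<-1/4$, we get $\Re(m\cdot F_{3,1})\gtrsim1/\ell$ if $\varepsilon_0$ is small. As $\Re s'(\lambda_o)>0$, we conclude that $\lambda_2>0$ for small $\varpi$.
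\end{proof}

\begin{rem}
By Proposition~\ref{equil} and the proof of Lemma~\ref{high}, the flow past the \emph{clamped} body has no eigenvalue with $\Re s\ge0$ for any $\lambda\le2\lambda_*$. The oscillations of Theorem~\ref{main} are therefore produced by the coupling between the liquid and the spring.
\end{rem}

\end{document}
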